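# Dualizing complexes over henselian rings, and localization of Gorenstein injective modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a henselian noetherian local ring has a dualizing complex if and only if its formal fibers are Gorenstein. Existence was known for excellent henselian rings, by Artin approximation. We replace approximation by a fiber criterion that needs no finiteness hypothesis. We then characterize the noetherian rings that have dualizing complexes étale locally. Over these rings, which include all quasi-excellent rings, Gorenstein injective modules are stable under localization and direct limits. Conversely, either stability property over $R[x,y]/(x,y)^2$ forces $R$ to lie in this class.

## 1. Introduction

Rings are commutative and noetherian unless we say otherwise. A ring $R$ *has Gorenstein formal fibers* if all the maps $R_{\mathfrak q}\to\widehat{R_{\mathfrak q}}$ have Gorenstein fibers. It is *Gor-2* if, for every prime $\mathfrak p$, the ring $(R/\mathfrak p)_f$ is Gorenstein for some $f\notin\mathfrak p$. Adapting Sharp's terminology [Sha], we call $R$ **quasi-acceptable** if it has both properties. Every quasi-excellent ring is quasi-acceptable.

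### Existence of dualizing complexes

The problem of deciding which rings have a dualizing complex goes back to Grothendieck and Hartshorne [Har, V.10]. The main known results are these.

* A ring with a dualizing complex is quasi-acceptable [Har, Sha]. Kawasaki [Kaw, Cor. 1.4] proved that a ring has a dualizing complex if and only if it is a quotient of a finite-dimensional Gorenstein ring.
* In dimension one, quasi-acceptability is sufficient [FFGR, Lyu]. In dimension two it is not, even for excellent local rings [Ogo, Nis].
* Hinich [Hin] proved existence for local rings with the approximation property; see also Rotthaus [Rot]. These are exactly the excellent henselian local rings.
* Lyu [Lyu] proved that an $I$-adically complete ring $S$ has a dualizing complex whenever $S/I$ does. He also treated étale-local existence for quasi-excellent rings.

For henselian rings, this leaves a gap between the necessary condition (Gorenstein formal fibers) and the sufficient one (geometrically regular formal fibers). We close it.

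**Theorem A.** *A henselian local ring has a dualizing complex if and only if its formal fibers are Gorenstein. More generally, if $(R,I)$ is a henselian pair, then $R$ has a dualizing complex if and only if $R/I$ has one and $R$ has Gorenstein formal fibers.*

By Kawasaki's theorem, it follows that **a henselian local ring is a quotient of a Gorenstein local ring if and only if its formal fibers are Gorenstein.**

The global statement allows infinite Krull dimension. Write $\mathsf D^b_f(R)$ for the derived category of complexes with bounded, finitely generated cohomology. Call $D\in\mathsf D^b_f(R)$ *pointwise dualizing* if every $D_{\mathfrak p}$ is dualizing. In finite Krull dimension this is the same as dualizing.

**Theorem B.** *The following are equivalent.*

* **(a)** *$R$ is quasi-acceptable.*
* **(b)** *Some faithfully flat étale $R$-algebra has a pointwise dualizing complex.*
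* **(c)** *There is $C\in\mathsf D^b_f(R)$ such that, for every prime $\mathfrak p$, the complex $C_{\mathfrak p}$ is nonzero and has finite injective dimension over $R_{\mathfrak p}$.*

### Gorenstein injective modules

An acyclic complex $T$ of injective modules is *totally acyclic* if $\operatorname{Hom}(E,T)$ is acyclic for every injective $E$. The cycles of such complexes are the *Gorenstein injective* modules.

Christensen, Foxby and Holm [CFH, §3] ask whether these modules are stable under localization and under direct limits. Both answers are positive for rings with a dualizing complex [CFrH]. Hua, Li and Zhang [HLZ] recently constructed two one-dimensional rings over which stability under direct sums fails. We prove the following.

**Theorem C.** *Put $B=R[x,y]/(x,y)^2$. Conditions (a)–(c) are also equivalent to each of the following.*

* **(d)** *Over every $R$-algebra $R'$ essentially of finite type:*
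  1. *a module $M$ is Gorenstein injective if and only if $M_{\mathfrak p}$ is Gorenstein injective over $R'_{\mathfrak p}$ for every prime $\mathfrak p$;*
  2. *the Gorenstein injective modules form a covering class, closed under direct limits and pure submodules;*
  3. *character modules of Gorenstein injective modules are Gorenstein flat.*
* **(e)** *Direct sums of Gorenstein injective $B$-modules are Gorenstein injective.*
* **(f)** *For every Gorenstein injective $B$-module $M$ and every prime $\mathfrak P$, the $B_{\mathfrak P}$-module $M_{\mathfrak P}$ is Gorenstein injective.*

In particular, both questions have a positive answer over every quasi-excellent ring. Every ring that is not quasi-acceptable yields a counterexample to both. To my knowledge, Theorems A, B and C are new.

### Method

Hai, Nguyen and dos Santos [HNS] show that the finiteness hypotheses in the fiber criterion for flatness can be dropped, provided the base is noetherian and *all* fibers are tested. They apply this to flat group schemes that are not of finite type.

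We apply the same idea to the flat groupoid defined by $\widehat R\rightrightarrows\widehat R\otimes_R\widehat R$, whose second ring need not be noetherian. A fiber test shows that the two pullbacks of a dualizing complex of $\widehat R$ differ by an invertible complex. This is enough to make the dualizing complex a direct summand of a finite complex defined over $R$. The henselian property then descends the summand.

## 2. Preliminaries

Complexes are indexed cohomologically. We write $k(\mathfrak p)$ for the residue field at $\mathfrak p$ and $E(R/\mathfrak p)$ for the injective hull.

A *dualizing complex* is an object $D\in\mathsf D^b_f(R)$ of finite injective dimension such that $R\to\operatorname{RHom}(D,D)$ is an isomorphism. Complete local rings have one. Existence passes to quotients and localizations, and implies finite Krull dimension [Har, Ch. V].

We use the dévissage of [HNS, §3] in a derived form, which goes back to Neeman [Nee].

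**Lemma 2.1 (fiber criterion).** *Let $Z$ be any complex of $R$-modules. Suppose that $k(\mathfrak p)\otimes^L_RZ=0$ for all $\mathfrak p$, or that $\operatorname{RHom}_R(k(\mathfrak p),Z)=0$ for all $\mathfrak p$. Then $Z=0$ in $\mathsf D(R)$.*

*Proof.* Let $\mathcal X$ be the kernel of $-\otimes^LZ$, respectively of $\operatorname{RHom}(-,Z)$. It is triangulated and closed under direct sums. It is therefore closed under filtered colimits of modules, since such a colimit has a left resolution by direct sums of members of the system.

Suppose $\mathfrak p$ is maximal among the primes with $R/\mathfrak p\notin\mathcal X$. Every finitely generated submodule of $k(\mathfrak p)/(R/\mathfrak p)$ is filtered by modules $R/\mathfrak q$ with $\mathfrak q\supsetneq\mathfrak p$. So this quotient lies in $\mathcal X$. As $k(\mathfrak p)\in\mathcal X$, we get $R/\mathfrak p\in\mathcal X$, a contradiction. A prime filtration of $R$ now gives $R\in\mathcal X$. ∎

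We need four standard facts.

**(F1) Bass numbers.** For $X\in\mathsf D^+(R)$, the number
$$\mu^i(\mathfrak p,X)=\dim_{k(\mathfrak p)}\operatorname{Ext}^i_{R_{\mathfrak p}}(k(\mathfrak p),X_{\mathfrak p})$$
counts the copies of $E(R/\mathfrak p)$ in degree $i$ of a minimal injective resolution. Put $\beta_{\mathfrak p}(X)=\sum_i\mu^i(\mathfrak p,X)$. If $X\in\mathsf D^b_f(R)$, then:

* $\beta_{\mathfrak p}(X)=0$ if and only if $X_{\mathfrak p}=0$;
* $\beta_{\mathfrak p}(X)<\infty$ if and only if $X_{\mathfrak p}$ has finite injective dimension;
* $\beta_{\mathfrak p}(X)=1$ if and only if $X_{\mathfrak p}$ is dualizing [Har, V.3.4].

For a local ring $O$, write $\mu^i(O)$ and $\beta(O)$ for the invariants of $O$ at its maximal ideal. Then $\beta(O)$ is $1$ if $O$ is Gorenstein and $\infty$ otherwise.

**(F2) Flat base change** [FT]. Let $R\to S$ be flat, let $\mathfrak P$ lie over $\mathfrak p$, and put $O=S_{\mathfrak P}/\mathfrak pS_{\mathfrak P}$. For every $X\in\mathsf D^+(R)$,
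$$\mu^n(\mathfrak P,S\otimes_RX)=\sum_{i+j=n}\mu^i(\mathfrak p,X)\,\mu^j(O).$$
Hence $\beta_{\mathfrak P}(S\otimes_RX)=\beta_{\mathfrak p}(X)\beta(O)$, where $0\cdot\infty=0$. No finite generation is needed. Indeed,
$$\operatorname{RHom}_{S_{\mathfrak P}}(O,S_{\mathfrak P}\otimes_RX)\cong O\otimes_{k(\mathfrak p)}\operatorname{RHom}_{R_{\mathfrak p}}(k(\mathfrak p),X_{\mathfrak p})$$
in $\mathsf D(O)$, and one applies $\operatorname{RHom}_O(k(\mathfrak P),-)$.

**(F3) Foxby equivalence** [AF, §3]. Let $D$ be dualizing over $S$, and let $X$ be any bounded complex of finite injective dimension. Then evaluation $\operatorname{RHom}_S(D,X)\otimes^L_SD\to X$ is an isomorphism. If also $X\in\mathsf D^b_f(S)$, then $\operatorname{RHom}_S(D,X)$ is perfect.

**(F4) Invertible complexes** [St, Tag 0FNT]. Let $A$ be a commutative ring, not necessarily noetherian. If $G\otimes^L_AF\cong A$, then $F$ is perfect, $F\cong\bigoplus_nH^n(F)[-n]$, and each $H^n(F)$ is finitely generated projective.

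## 3. Proof of Theorem A

**Proposition 3.1.** *Let $R\to S$ be flat with Gorenstein fibers, and let $D$ be a dualizing complex of $S$. Then $D$ is a direct summand, in $\mathsf D(S)$, of $S\otimes_RM$ for some $M\in\mathsf D^b_f(R)$.*

*Proof.* Represent $D$ by a bounded complex of injective $S$-modules, zero in degrees $>b$. Let $X=S\otimes_RD$, with $S$ acting on the **left** factor.

*Step 1: $X$ has finite injective dimension over $S$.* By flatness, the terms of $D$ are injective over $R$. So the Bass numbers of $D$ over $R$ vanish in degrees $>b$. The local rings of the fibers are Gorenstein of dimension at most $\dim S<\infty$. By (F2), all Bass numbers of $X$ vanish in degrees $>b+\dim S$.

*Step 2: the two pullbacks of $D$ differ by an invertible complex.* Let $A=S\otimes_RS$, which need not be noetherian. Let $p_1,p_2:S\to A$ be the two flat structure maps, and put
$$D_i=A\otimes_{p_i,S}D,\qquad F=\operatorname{RHom}_A(D_1,D_2),\qquad G=\operatorname{RHom}_A(D_2,D_1).$$
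The restriction of $D_2$ along $p_1$ is $X$. By adjunction, the evaluation map
$$F\otimes^L_AD_1\longrightarrow D_2 \tag{3.1}$$
restricts along $p_1$ to the evaluation map $\operatorname{RHom}_S(D,X)\otimes^L_SD\to X$. So (3.1) is an isomorphism, by Step 1 and (F3). By symmetry, $G\otimes^L_AD_2\to D_1$ is an isomorphism.

Since $p_1$ is flat and $D\in\mathsf D^b_f(S)$, the homothety $A\to\operatorname{RHom}_A(D_1,D_1)$ is an isomorphism. Composition therefore gives a map
$$c:G\otimes^L_AF\longrightarrow A.$$
The map $c\otimes^L_AD_1$ is the composite of the two evaluations, so it is an isomorphism.

Let $Z$ be the cone of $c$, viewed over the noetherian ring $S$ through $p_1$. Then $Z\otimes^L_SD=0$. Hence, for every prime $\mathfrak P$ of $S$,
$$\bigl(k(\mathfrak P)\otimes^L_SZ\bigr)\otimes_{k(\mathfrak P)}\bigl(k(\mathfrak P)\otimes^L_SD\bigr)=0.$$
The second factor is nonzero by Nakayama's lemma. So every derived fiber of $Z$ vanishes, and $Z=0$ by Lemma 2.1. Thus (F4) applies to $F$.

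*Step 3: $D$ is a direct summand of $X$.* Let $\delta:A\to S$ be multiplication, and write $\delta^*=S\otimes^L_A-$. Then $\delta^*D_i\cong D$ for $i=1,2$, so (3.1) gives $\delta^*F\otimes^L_SD\cong D$. As $\delta^*F$ is perfect,
$$\delta^*F\cong\operatorname{RHom}_S(D,\delta^*F\otimes^L_SD)\cong S.$$
By (F4), it follows that $S\otimes_AH^0(F)\cong S$ and that $S\otimes_AH^n(F)=0$ for $n\ne0$.

Since $\delta$ is surjective, a generator of $S\otimes_AH^0(F)$ lifts to $H^0(F)$. The lift is a map $A\to F$ that becomes an isomorphism under $\delta^*$. Tensoring it with $D_1$ and using (3.1), we obtain
$$\sigma:D_1\to D_2\quad\text{with }\delta^*\sigma\text{ an isomorphism}.$$

Let $\eta_i:D_i\to\delta^*D_i$ be the adjunction units in $\mathsf D(A)$, so that $\eta_2\sigma=(\delta^*\sigma)\eta_1$. Restrict along $p_1$, and let $j:D\to D_1$ be the canonical map. Then $\eta_1j$ is an isomorphism, because $\delta p_1=\mathrm{id}_S$. Hence $\eta_2\sigma j$ is an isomorphism, and $\sigma j:D\to X$ is a split monomorphism in $\mathsf D(S)$.

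*Step 4: passage to a finite complex.* The bounded complex $D$ is the filtered union of its subcomplexes $M$ of finitely generated $R$-modules. Thus $X=\varinjlim S\otimes_RM$, and all these complexes lie in a fixed range of degrees. Since $D$ has a bounded above resolution by finite free $S$-modules,
$$\operatorname{Hom}_{\mathsf D(S)}(D,X)=\varinjlim\operatorname{Hom}_{\mathsf D(S)}(D,S\otimes_RM).$$
So $\sigma j$ factors through a map $D\to S\otimes_RM$, which is again a split monomorphism. ∎

**Proposition 3.2.** *Let $(R,I)$ be a henselian pair, and let $S$ be the $I$-adic completion of $R$. If $R\to S$ has Gorenstein fibers, then every dualizing complex $D$ of $S$ is isomorphic to $S\otimes_RD_0$ for a dualizing complex $D_0$ of $R$.*

*Proof.* Take $M$ as in Proposition 3.1. We use the classical argument of lifting idempotents. The possibly noncommutative ring $\Lambda=\operatorname{End}_{\mathsf D(R)}(M)$ is a finite $R$-algebra, and
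$$S\otimes_R\Lambda=\operatorname{End}_{\mathsf D(S)}(S\otimes_RM).$$
Let $e\in S\otimes_R\Lambda$ be an idempotent with image $D$. Since $S/IS=R/I$, there is $z\in\Lambda$ congruent to $e$ modulo $I$.

The subring $R[z]\subset\Lambda$ is commutative and finite over $R$. Put $J=R[z]\cap I\Lambda$. Cayley–Hamilton, applied to multiplication on $\Lambda$, gives
$$IR[z]\subset J\subset\sqrt{IR[z]}.$$
Hence $(R[z],J)$ is a henselian pair. As $z^2-z\in J$, there is an idempotent $e'\in R[z]$ congruent to $z$ modulo $J$.

The element $u=ee'+(1-e)(1-e')$ of $S\otimes_R\Lambda$ is congruent to $1$ modulo $I$. It is a unit, because $IS$ lies in the Jacobson radical of $S$. Moreover $eu=ue'$. Idempotents split in $\mathsf D(R)$, so $e'$ has an image $D_0\in\mathsf D^b_f(R)$, and $S\otimes_RD_0\cong D$.

The map $R\to S$ is faithfully flat, so the homothety of $D_0$ is an isomorphism. For every ideal $\mathfrak a$ of $R$,
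$$S\otimes_R\operatorname{Ext}^i_R(R/\mathfrak a,D_0)\cong\operatorname{Ext}^i_S(S/\mathfrak aS,D).$$
The right side vanishes above a bound independent of $\mathfrak a$. Thus $D_0$ has finite injective dimension. ∎

*Proof of Theorem A.* Necessity is classical [Har, V.10]. For sufficiency, let $S$ be the $I$-adic completion of $R$, where $I$ is the maximal ideal in the local case. The ring $S$ has a dualizing complex. In the local case this follows from Cohen's structure theorem, and in general from Lyu's lifting theorem quoted in §1.

Let $\mathfrak n$ be a maximal ideal of $S$, lying over $\mathfrak m\subset R$. Then $\widehat{S_{\mathfrak n}}=\widehat{R_{\mathfrak m}}$. So each fiber of $R_{\mathfrak m}\to S_{\mathfrak n}$ has a formal fiber of $R_{\mathfrak m}$ as a faithfully flat extension, and is therefore Gorenstein. Now apply Proposition 3.2. ∎

## 4. Proof of Theorem B

The next lemma is a variant, for complexes, of Takahashi's results on openness of loci [Tak].

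**Lemma 4.1.** *Let $X\in\mathsf D^b_f(R)$ satisfy $\beta_{\mathfrak p}(X)<\infty$. Then there is $g\notin\mathfrak p$ such that*
$$\beta_{\mathfrak q}(X)=\beta_{\mathfrak p}(X)\,\beta\bigl((R/\mathfrak p)_{\mathfrak q}\bigr)\qquad\text{for all primes }\mathfrak q\supset\mathfrak p\text{ with }g\notin\mathfrak q.$$

*Proof.* We may invert finitely many elements outside $\mathfrak p$. Put $\bar R=R/\mathfrak p$ and $Y^j=\operatorname{Ext}^j_R(\bar R,X)$. Let $K$ be the Koszul complex on $r$ generators of $\mathfrak p$. We may assume that its cohomology modules are free over $\bar R$.

Choose $j_0$ with $\operatorname{Ext}^j_R(K,X)=0$ for $j\ge j_0$. The triangle $\tau^{<0}K\to K\to\bar R$ shows that, for $j\ge j_0$,
$$Y^{j-1-i}=0\ \text{ for }1\le i\le r\quad\Longrightarrow\quad Y^j=0.$$
Choose $n\ge j_0$ with $(Y^j)_{\mathfrak p}=0$ for $j\ge n$. After inverting an element, $Y^n=\dots=Y^{n+r}=0$. By induction, $Y^j=0$ for all $j\ge n$.

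After inverting one more element, the finitely many nonzero $Y^j$ are free over $\bar R$. Then $\operatorname{RHom}_R(\bar R,X)$ is isomorphic in $\mathsf D(\bar R)$ to a sum of $\beta_{\mathfrak p}(X)$ shifts of $\bar R$. Localize at $\mathfrak q$ and apply $\operatorname{RHom}_{\bar R_{\mathfrak q}}(k(\mathfrak q),-)$. ∎

**Lemma 4.2.** *Let $C\in\mathsf D^b_f(R)$, let $\mathfrak p$ be a prime with $C_{\mathfrak p}\neq0$, and let $f\notin\mathfrak p$. Suppose that*
$$\beta_{\mathfrak Q}\bigl(\widehat{R_{\mathfrak q}}\otimes_RC\bigr)<\infty$$
*for every prime $\mathfrak q$ of $R$ and every prime $\mathfrak Q$ of $\widehat{R_{\mathfrak q}}$ not containing $f$. Then the fiber over $\mathfrak p$ of each map $R\to\widehat{R_{\mathfrak q}}$ is Gorenstein, and $(R/\mathfrak p)_h$ is Gorenstein for some $h\notin\mathfrak p$.*

*Proof.* We have $\beta_{\mathfrak p}(C)>0$. Applying (F2) at the primes $\mathfrak Q$ over $\mathfrak p$ gives the first claim. Applying it at the maximal ideal of $\widehat{R_{\mathfrak q}}$ gives $\beta_{\mathfrak q}(C)<\infty$ whenever $f\notin\mathfrak q$. The second claim follows from Lemma 4.1, with $h=fg$. ∎

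### (c) ⇒ (a)

By (F2), each $\widehat{R_{\mathfrak q}}\otimes_RC$ has finite injective dimension, and hence so do its localizations. Apply Lemma 4.2 to every $\mathfrak p$, with $f=1$.

### (a) ⇒ (b)

Every étale $R$-algebra $R'$ is Gor-2. Indeed, let $\mathfrak q'$ lie over $\mathfrak q$. The ring $R'/\mathfrak qR'$ is reduced, has $\mathfrak q'$ as a minimal prime, and becomes Gorenstein after inverting an element of $R\smallsetminus\mathfrak q$.

Fix $\mathfrak p$. The henselization $R^h_{\mathfrak p}$ is ind-étale over $R_{\mathfrak p}$. So the fibers of $R^h_{\mathfrak p}\to\widehat{R_{\mathfrak p}}$ have the same local rings as those of $R_{\mathfrak p}\to\widehat{R_{\mathfrak p}}$. By Proposition 3.2, $R^h_{\mathfrak p}$ has a dualizing complex.

Represent it by a bounded complex of finitely presented modules. This descends to such a complex $D'$ over an étale neighborhood $(R',\mathfrak p')$ of $\mathfrak p$. By (F2), $\beta_{\mathfrak p'}(D')=1$.

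The locus where $D'$ is dualizing is stable under generization. If it contains $\mathfrak q'$, then it contains a nonempty open subset of $V(\mathfrak q')$, by Lemma 4.1 and the Gor-2 property. It is therefore open [Mat, Thm. 24.2]. After shrinking $R'$, the complex $D'$ is pointwise dualizing. Étale maps are open, so a finite product of such algebras $R'$ is faithfully flat over $R$.

### (b) ⇒ (c)

*Step 1: reduction to a Zariski cover.* This is the standard refinement of an étale cover by a finite one. Étale maps are locally standard étale. So there are finitely many algebras
$$R_i=(R[t]/(g_i))_{h_i},\qquad g_i\text{ monic},$$
that have pointwise dualizing complexes and whose spectra together surject onto $\operatorname{Spec}R$. Adjoin roots one at a time to obtain a finite free, faithfully flat $R$-algebra $\tilde R$ over which every $g_i$ splits into linear factors. Each stage has the form $O\to O[t]/(g)$ with $g$ monic. Such a map is flat with Gorenstein fibers, and its base changes have the same form.

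Let $\mathfrak Q$ be a prime of $\tilde R$. For some $i$ we have $R_i\otimes_Rk(\mathfrak Q)\ne0$. Hence some root $b\in\tilde R$ of $g_i$ satisfies $h_i(b)\notin\mathfrak Q$. Put $R''=\tilde R[1/h_i(b)]$. The map $R_i\to R''$, $t\mapsto b$, factors as
$$R_i\to R_i\otimes_RR''\to R''.$$
The first map is a localization of a tower of the above kind. The second comes from a section of an étale morphism, so it is a localization. By (F2), $R''$ has a pointwise dualizing complex. Thus $\operatorname{Spec}\tilde R$ has a finite cover by affine opens with pointwise dualizing complexes.

It suffices to prove (c) for $\tilde R$. Indeed, suppose that $C$ works for $\tilde R$, and let $\mathfrak p$ be a prime of $R$. Then $C_{\mathfrak p}$ is nonzero and has finite injective dimension over the semilocal ring $\tilde R_{\mathfrak p}$. By flatness it has finite injective dimension over $R_{\mathfrak p}$. Also $C\in\mathsf D^b_f(R)$, since $\tilde R$ is finite over $R$.

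*Step 2: gluing.* We follow the familiar pattern for gluing compact generators; compare [Toë]. Call a bounded complex with coherent cohomology *good* if all its stalks have finite injective dimension.

Let $U,V\subset\operatorname{Spec}\tilde R$ be open. Suppose that $U$ has a good complex $C$ with full support, and that $V$ is affine with a pointwise dualizing complex $D$. By induction on the size of the cover, it suffices to construct a good complex with full support on $U\cup V$.

On $W=U\cap V$, put $P=R\mathcal Hom(D,C)$. It is bounded below with coherent cohomology. By (F3), its stalks are perfect and $P\otimes^LD\cong C$ on $W$. Nakayama's lemma gives
$$\sup P_w+\sup D_w=\sup C_w\qquad(w\in W),$$
where $\sup$ is the top degree of cohomology. Hence $P$ is bounded. A bounded coherent complex with perfect stalks is perfect.

By Thomason–Trobaugh [TT, 5.2.2], a perfect complex on $W$ with zero class in $K_0$ extends to a perfect complex on $V$. So $P\oplus P[1]$ extends to a perfect complex $P'$ on $V$. Glue $C\oplus C[1]$ on $U$ to $P'\otimes^LD$ on $V$. This gives a good complex whose support contains $U$.

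Let $K$ be a Koszul complex on $V$ with support $V\smallsetminus W$. Glue $0$ on $U$ to $K\otimes D$ on $V$. The direct sum of the two glued complexes is good and has full support. This proves Theorem B. ∎

**Corollary 4.3.** *Algebras essentially of finite type over a quasi-acceptable ring are quasi-acceptable.*

*Proof.* Condition (a) passes to quotients. By (F2), condition (c) passes to polynomial rings and localizations. ∎

## 5. Gorenstein injective modules over quasi-acceptable rings

Let $\mathcal N(R)$ be the class of complexes $T$ of injective modules such that $\operatorname{Hom}_R(E,T)$ is acyclic for every injective $E$. It suffices to test the modules $E(R/\mathfrak p)$. The class is closed under products, shifts, summands and homotopy equivalences between complexes of injectives. Its acyclic members are the totally acyclic complexes.

We record three facts about a complex $T$ of injective modules.

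**(G1)** The functor $\operatorname{Hom}(-,T)$ preserves quasi-isomorphisms of bounded complexes. Indeed, it is exact, and a bounded acyclic complex is a finite extension of contractible complexes. In particular, if $T\in\mathcal N(R)$, then $\operatorname{Hom}(X,T)$ is acyclic for every bounded $X$ of finite injective dimension.

**(G2)** If $T$ is acyclic with Gorenstein injective cycles, then it is totally acyclic. This holds because $\operatorname{Ext}^1(E,M)=0$ for $E$ injective and $M$ Gorenstein injective.

**(G3)** For a flat module $F$ and a bounded complex $X$,
$$\operatorname{RHom}(F,\operatorname{Hom}(X,T))\cong\operatorname{Hom}(F\otimes X,T).$$
To see this, note that the terms of $\operatorname{Hom}(X,T)$ are cotorsion: $\operatorname{Ext}^1(F',-)$ vanishes on them for all flat $F'$. Every acyclic complex of cotorsion modules has cotorsion cycles [BCE], and so stays acyclic under $\operatorname{Hom}(F,-)$. Apply this to the cone of a semi-injective resolution of $\operatorname{Hom}(X,T)$.

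The next proposition extends a criterion of Iyengar and Krause [IK] for rings with a dualizing complex.

**Proposition 5.1.** *Let $C$ be a bounded complex of finitely generated modules satisfying (c). A complex $T$ of injective modules lies in $\mathcal N(R)$ if and only if $\operatorname{Hom}_R(C,T)$ is acyclic.*

*Proof.* Suppose $T\in\mathcal N(R)$. Each $C_{\mathfrak p}$ has finite injective dimension over $R$. By (G3) and (G1),
$$\operatorname{RHom}(R_{\mathfrak p},\operatorname{Hom}(C,T))\cong\operatorname{Hom}(C_{\mathfrak p},T)\cong0.$$
Hence $\operatorname{RHom}(k(\mathfrak p),\operatorname{Hom}(C,T))=0$ for all $\mathfrak p$, and Lemma 2.1 applies.

Conversely, suppose $\operatorname{Hom}(C,T)$ is acyclic. Fix $\mathfrak p=(a_1,\dots,a_r)$, and put
$$E=E(R/\mathfrak p),\qquad S=\operatorname{End}_R(E)=\widehat{R_{\mathfrak p}},\qquad Y=\operatorname{Hom}_R(E,T).$$
We must show that the complex of $S$-modules $Y$ is acyclic. Let $K_j$ be the Koszul complex over $R$ on $a_1,\dots,a_j$.

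By (G3), $\operatorname{Hom}(K_r\otimes C_{\mathfrak p},T)$ is acyclic. Over $R_{\mathfrak p}$, the complex $K_r\otimes C_{\mathfrak p}$ has finite injective dimension and nonzero cohomology of finite length. Its minimal injective resolution is therefore a bounded complex of finite sums of copies of $E$. Write it as $P\otimes_SE$, where $P$ is a noncontractible bounded complex of finite free $S$-modules.

By (G1), $\operatorname{Hom}_S(P,S)\otimes_SY$ is acyclic. Taking the derived tensor product with the residue field gives $k(\mathfrak p)\otimes^L_SY=0$. Hence $Y$ is killed by derived tensor product with any bounded $S$-complex having cohomology of finite length.

Put $Y_j=\operatorname{Hom}_R(K_j\otimes E,T)$. We have just shown that $Y_r$ is acyclic. If $Y_j$ is acyclic, then $a_j$ acts invertibly on the cohomology of $Y_{j-1}$. So (G3) gives
$$Y_{j-1}\cong\operatorname{RHom}(R[1/a_j],Y_{j-1})\cong\operatorname{Hom}(K_{j-1}\otimes E[1/a_j],T)=0.$$
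By descending induction, $Y_0=Y$ is acyclic. ∎

### (a) ⇒ (d)

By Corollary 4.3 we may take $R'=R$. Choose $C$ as in Proposition 5.1, using Theorem B. A complex $T$ of injectives is then totally acyclic exactly when $\operatorname{Hom}(R\oplus C,T)$ is acyclic. This condition localizes, and $C_{\mathfrak p}$ satisfies (c) over $R_{\mathfrak p}$. So Gorenstein injectivity localizes.

Write $(-)^+=\operatorname{Hom}_{\mathbb Z}(-,\mathbb Q/\mathbb Z)$, and let $T$ be totally acyclic. Then $T^+$ is an acyclic complex of flat modules, and $T^{++}$ is a complex of injectives. The complex
$$\operatorname{Hom}(C,T^{++})\cong\operatorname{Hom}(C,T)^{++}$$
is acyclic, so $T^{++}\in\mathcal N(R)$. Hence $(E\otimes T^+)^+\cong\operatorname{Hom}(E,T^{++})$ is acyclic for every injective $E$. So $E\otimes T^+$ is acyclic, and by definition the cycles of $T^+$ are Gorenstein flat. This proves (d3).

Iacob [Iac] proved that (d3) implies (d2) over any noetherian ring.

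Finally, suppose each $M_{\mathfrak p}$ is Gorenstein injective over $R_{\mathfrak p}$. A totally acyclic $R_{\mathfrak p}$-complex $T$ is totally acyclic over $R$, since $\operatorname{Hom}_R(E,T)=\operatorname{Hom}_{R_{\mathfrak p}}(E_{\mathfrak p},T)$. Thus $\prod_{\mathfrak p}M_{\mathfrak p}$ is Gorenstein injective over $R$. By (d2), so is its pure submodule $M$. This completes (d1).

### (d) ⇒ (e) ⇒ (f)

The first implication is immediate. Assume (e). By (G2), direct sums of totally acyclic $B$-complexes are totally acyclic.

Let $T$ be totally acyclic, and let $P\to B_{\mathfrak P}$ be a free resolution over $B$. Each $P^{\ge-n}\otimes T$ is totally acyclic. The degreewise split exact sequence
$$0\to\bigoplus_nP^{\ge-n}\otimes T\xrightarrow{\,1-\mathrm{shift}\,}\bigoplus_nP^{\ge-n}\otimes T\to P\otimes T\to0$$
shows that $P\otimes T$ is totally acyclic.

The cone $Z$ of $P\to B_{\mathfrak P}$ is a bounded above acyclic complex of flat modules. So $Z\otimes T$ is a complex of injectives, and
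$$\operatorname{Hom}(N,Z\otimes T)\cong Z\otimes\operatorname{Hom}(N,T)$$
is acyclic for every finitely generated $N$. Thus $Z\otimes T$ is acyclic, and its cycles are injective by Baer's criterion. It is therefore contractible. Hence $T_{\mathfrak P}$ is homotopy equivalent to $P\otimes T$. It is totally acyclic over $B$, and so also over $B_{\mathfrak P}$.

## 6. The converse: (f) ⇒ (a)

Assume (f), and fix a prime $\mathfrak p$ of $R$. We construct $C$ and $f$ satisfying the hypotheses of Lemma 4.2.

### Step 1. If $T\in\mathcal N(R)$, then $T_{\mathfrak p}\in\mathcal N(R_{\mathfrak p})$.

We use an acyclic complex over $B$ that is not totally acyclic. For this phenomenon over rings with square-zero radical, see [IK]. Nilpotent extensions are also used in [HLZ].

Let $W$ be the free $R$-module with basis $e_1,e_2,\dots$. Define endomorphisms $\varphi,\psi$ of $W$ by
$$\varphi(e_{2n})=e_n=\psi(e_{2n-1}),\qquad\varphi(e_{2n-1})=0=\psi(e_{2n}).$$
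Let $V$ be the complex with $B\otimes_RW$ in every degree and differential $x\otimes\varphi+y\otimes\psi$. The differential maps $1\otimes W$ isomorphically onto $(x,y)\otimes W$ and kills the latter. So $V$ is contractible over $R$.

Let $\omega=\operatorname{Hom}_R(B,R)$, with dual basis $1^*,x^*,y^*$. The differential of $V'=\omega\otimes_BV$ is
$$x^*\otimes w\mapsto1^*\otimes\varphi w,\qquad y^*\otimes w\mapsto1^*\otimes\psi w,\qquad1^*\otimes w\mapsto0.$$
Over $R$, the elements $x^*\otimes e_{2n}$ and $1^*\otimes e_n$ span a contractible summand of $V'$. It has a complement with zero differential, with basis
$$x^*\otimes e_{2n-1},\qquad y^*\otimes e_{2n},\qquad y^*\otimes e_{2n-1}-x^*\otimes e_{2n}$$
in each degree. Consequently $\operatorname{Hom}_R(V',T)$ is homotopy equivalent to a product of shifts of $T$, and it has $T$ as a direct summand.

Now $U=\operatorname{Hom}_R(V,T)$ is an acyclic complex of injective $B$-modules, and $\operatorname{Hom}_B(\omega,U)=\operatorname{Hom}_R(V',T)$. The injective $B$-modules are the summands of the modules $\omega\otimes_RE=\operatorname{Hom}_R(B,E)$, with $E$ injective over $R$. The complex
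$$\operatorname{Hom}_B(\omega\otimes_RE,U)=\operatorname{Hom}_R(E,\operatorname{Hom}_R(V',T))$$
is acyclic. So $U$ is totally acyclic.

The ring $B_{\mathfrak p}$ is the localization of $B$ at its unique prime over $\mathfrak p$. By (f) and (G2), $U_{\mathfrak p}$ is totally acyclic. Hence, for every injective $R_{\mathfrak p}$-module $E$, the complex
$$\operatorname{Hom}_{B_{\mathfrak p}}(\omega\otimes_RE,U_{\mathfrak p})=\operatorname{Hom}_{R_{\mathfrak p}}\bigl(E,\operatorname{Hom}_R(V',T)_{\mathfrak p}\bigr)$$
is acyclic. So is its summand $\operatorname{Hom}_{R_{\mathfrak p}}(E,T_{\mathfrak p})$.

### Step 2. A uniform annihilator.

Tensor $E(R/\mathfrak p)$ with the Koszul complex on generators of $\mathfrak p$. The result is a bounded complex of injective $R_{\mathfrak p}$-modules with nonzero cohomology of finite length. Choose a bounded complex $C$ of finitely generated $R$-modules such that $C_{\mathfrak p}$ is quasi-isomorphic to it.

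By Step 1 and (G1), $\operatorname{Hom}_R(C,T)_{\mathfrak p}$ is acyclic for every $T\in\mathcal N(R)$. We claim that a single $f\notin\mathfrak p$ satisfies
$$f\cdot H^0\operatorname{Hom}_R(C,T)=0\qquad\text{for all }T\in\mathcal N(R).\tag{6.1}$$
Otherwise, for each $f\notin\mathfrak p$ choose $T^{(f)}\in\mathcal N(R)$ and a class $z_f\in H^0\operatorname{Hom}_R(C,T^{(f)})$ with $fz_f\ne0$. The class $(z_f)_f$ in $H^0\operatorname{Hom}_R(C,\prod_fT^{(f)})$ survives localization at $\mathfrak p$. This is impossible, since the product lies in $\mathcal N(R)$.

From now on, fix a prime $\mathfrak q$ of $R$. Put $S=\widehat{R_{\mathfrak q}}$ and $C_S=S\otimes_RC$.

### Step 3. Annihilation of high Ext groups.

*Let $K$ be a bounded complex of finite free $S$-modules with cohomology of finite length. Then, for every $S$-module $N$,*
$$f\cdot\operatorname{Ext}^i_S(N,C_S\otimes_SK)=0\qquad\text{for }i\gg0.\tag{6.2}$$

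Put $X=C_S\otimes_SK$, and let $\iota:X\to J$ be a bounded below injective resolution. Let $D$ be a dualizing complex of $S$, represented by a bounded complex of injectives. Choose a semifree resolution $L\to\operatorname{Hom}_S(D,J)$. Evaluation gives a complex of injective $S$-modules
$$T=\operatorname{Cone}(D\otimes_SL\to J).$$

We first show that $T\in\mathcal N(S)$. Choose a quasi-isomorphism $D'\to D$ from a bounded complex of finitely generated modules. Consider
$$L\longrightarrow\operatorname{Hom}_S(D',D)\otimes_SL=\operatorname{Hom}_S(D',D\otimes_SL)\longrightarrow\operatorname{Hom}_S(D',J).$$
The first map is a quasi-isomorphism because $D$ is dualizing. The composite is one by the choice of $L$. So $\operatorname{Hom}_S(D',T)$ is acyclic, and Proposition 5.1 gives $T\in\mathcal N(S)$.

Next we show that $T'=\operatorname{Hom}_S(K,T)$ lies in $\mathcal N(R)$. Its terms are injective over $R$ by flatness. For $E=E(R/\mathfrak r)$ we have $\operatorname{Hom}_R(E,T')=\operatorname{Hom}_S(S\otimes_RE,T')$, and there are three cases.

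* If $\mathfrak r\not\subset\mathfrak q$, then $S\otimes_RE=0$.
* If $\mathfrak r\subsetneq\mathfrak q$, choose $a\in\mathfrak q\smallsetminus\mathfrak r$. It acts invertibly on $E$, while a power of it is null-homotopic on $K$. So $\operatorname{Hom}_R(E,T')$ is acyclic.
* If $\mathfrak r=\mathfrak q$, then $S\otimes_RE=E$ is injective over $S$, and acyclicity follows from $T\in\mathcal N(S)$.

Since $\operatorname{Hom}_R(C,T')=\operatorname{Hom}_S(X,T)$, equation (6.1) shows that $f$ times the composite $X\to J\to T$ is null-homotopic. Hence $f\iota$ factors, up to homotopy, through $D\otimes_SL$.

The semifree complex $L$ is a filtered union of bounded subcomplexes $L'$ of finite free modules. As $X$ is bounded with finitely generated terms, $f\iota$ factors up to homotopy through some $D\otimes_SL'$. This is a bounded complex of injectives, which proves (6.2).

### Step 4. We have $\beta_{\mathfrak Q}(C_S)<\infty$ for every prime $\mathfrak Q$ of $S$ not containing $f$.

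Finite injective dimension is preserved by localization. So we may take $\mathfrak Q$ maximal among the primes not containing $f$. Let $K_0$ be the Koszul complex on generators of $\mathfrak Q$, and consider the finitely generated modules
$$H^i=\operatorname{Ext}^i_S(S/\mathfrak Q,C_S\otimes_SK_0).$$
We claim that $fH^i=0$ for $i\gg0$.

If $f$ is a unit of $S$, then $\mathfrak Q$ is the maximal ideal, and (6.2) applies to $K_0$.

Otherwise, $(S/\mathfrak Q)_f$ is a field and $f$ is a nonunit, so $\dim S/\mathfrak Q=1$. The cone $K$ of multiplication by $f^2$ on $K_0$ then has cohomology of finite length. The long exact sequence gives an injection
$$H^i/f^2H^i\hookrightarrow\operatorname{Ext}^i_S(S/\mathfrak Q,C_S\otimes_SK).$$
By (6.2), $fH^i=f^2H^i$ for $i\gg0$. Nakayama's lemma proves the claim.

The differential of $K_0$ vanishes modulo $\mathfrak Q$. So $\operatorname{Ext}^i_S(S/\mathfrak Q,C_S)$ is a direct summand of $H^i$. Localizing at $\mathfrak Q$ gives $\mu^i(\mathfrak Q,C_S)=0$ for $i\gg0$, as required.

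Since $\mathfrak q$ was arbitrary, Lemma 4.2 applies to $\mathfrak p$, $C$ and $f$. Since $\mathfrak p$ was arbitrary, $R$ is quasi-acceptable. This completes the proof of Theorem C. ∎

**Examples.** Each of the two conditions in the definition of quasi-acceptability can fail on its own.

1. Ferrand and Raynaud [FR, §3] construct a one-dimensional local domain $R$ with a non-Gorenstein formal fiber. Then $R[x,y]/(x,y)^2$ is a one-dimensional Cohen–Macaulay local ring over which Gorenstein injectivity does not localize.
2. Hochster's construction [Hoc] gives a locally excellent ring $R$ that is not Gor-2. Gorenstein injectivity then fails to localize over $R[x,y]/(x,y)^2$, although it localizes over each local ring of that ring.
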